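# Observability inequalities and null controllability for planar parabolic equations with bounded measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat equation on a bounded Lipschitz domain of the plane. The conductivity matrix and the density are time independent, bounded, measurable and uniformly positive. We prove null controllability in any positive time from any nonempty open set. No regularity of the coefficients and no restriction on the ellipticity ratio are needed, and the cost depends on the coefficients only through their bounds. The main tool is a three-ball inequality for elliptic systems, proved with weights built from the coefficient itself.

## 1. Introduction

Diffusion in a composite or disordered plate is described by

$$
\begin{cases}\rho\,y_t-\operatorname{div}(A\nabla y)=h1_\omega&\text{in }(0,T)\times\Omega,\\ y=0&\text{on }(0,T)\times\partial\Omega,\\ y(0)=y_0.\end{cases}\tag{1.1}
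$$

The natural assumption for such a medium is the following.

**Hypothesis 1.1.** The set $\Omega\subset\mathbb R^2$ is a bounded connected Lipschitz domain and $\omega\subset\Omega$ is open and nonempty. The real symmetric matrix $A(x)$ and the function $\rho(x)$ are measurable, with $K^{-1}\le A\le K$ and $K^{-1}\le\rho\le K$.

For smooth coefficients, null controllability of (1.1) is due to Lebeau and Robbiano [18] and to Fursikov and Imanuvilov [12]. Carleman estimates also cover Lipschitz coefficients, jumps across smooth interfaces [8, 19] and unbounded lower order terms [17]. In one space dimension much more is known. Coefficients of bounded variation were treated in [9], bounded measurable ones by Alessandrini and Escauriaza [2], and non smooth degenerate ones in [11, 22]. In dimension three and higher the property can fail even for Hölder matrices, since an eigenfunction may have compact support [10]. For scalar Hölder conductivities, see the recent elliptic uniqueness theorem [20].

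The plane is the remaining case. Real solutions of planar elliptic equations with measurable coefficients have the unique continuation property [3, 6]. Logunov, Malinnikova, Nadirashvili and Nazarov [21] used quasiconformal maps to obtain nearly sharp estimates in the presence of a real potential. These methods concern one real equation, whereas observability concerns sums of many eigenfunctions. To our knowledge, null controllability under Hypothesis 1.1 alone has remained open. We prove it here.

**Theorem 1.1.** *Assume Hypothesis 1.1. For every $T>0$ and $y_0\in L^2(\Omega)$ there is $h\in L^2((0,T)\times\omega)$ such that the solution of (1.1) satisfies $y(T)=0$. Moreover,*
$$\|h\|_{L^2}\le\exp\exp\big(C(1+T^{-1/a})\big)\|y_0\|_{L^2},$$
*where $C,a>0$ depend only on $K,\Omega,\omega$.*

Our method has some resemblance to an idea of Fragnelli and Mugnai [11]. Their weight solves $(a\psi')'=\text{const}$, so that the rough coefficient is absorbed into the weight, and a Hardy–Poincaré inequality recovers what is lost where the estimate degenerates. Our weights are logarithmic potentials in coordinates built from $A$. Our estimate degenerates where the gradient of the solution is small, and there it is restored by a Hardy-type term, furnished by a hyperbolic metric.

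To pass from one equation to a system we take a random projection of the solution. This yields observability of the eigenvalues below $\Lambda$ in time $C/\log\Lambda$, which just fails to be summable over dyadic $\Lambda$. The missing gain comes from the fact that every bounded coefficient is close to a constant one, in the sense of homogenization, at most points and scales.

Section 2 collects the tools. Section 3 contains the estimate for a scalar function, and Section 4 the three-ball inequality for systems. In Section 5 we deduce observability and Theorem 1.1. Section 6 contains some comments, and one technical lemma is proved in the Appendix.

## 2. Mathematical tools and preliminary results

In the local statements, $C,c>0$ depend only on $K$, and $f\approx g$ means $cg\le f\le Cg$. We write $\langle f\rangle_E$ for an average and $\mathcal M$ for the maximal function on the bounded region under consideration. Balls in the $x$-plane are denoted by $B$ and discs in the $z$-plane by $D$. A nonnegative function $\mu$ is identified with the measure $\mu\,dz$.

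### 2.1. Well-posedness and elliptic estimates

The Dirichlet operator $\mathcal L=-\rho^{-1}\operatorname{div}(A\nabla\cdot)$ is positive and self-adjoint in $L^2(\Omega,\rho\,dx)$, so (1.1) is well posed. Let $E_\Lambda$ be its spectral subspace for $[0,\Lambda]$.

We use the De Giorgi–Moser estimates [13, Ch. 8]. In particular, if $\operatorname{div}(A\nabla v)=f$, then for some $\alpha\in(0,1)$ and all $r\le R$,
$$\operatorname{osc}_{B(x,r)}v\le C(r/R)^\alpha\Big(\sup_{B(x,R)}|v|+R^2\|f\|_{L^\infty(B(x,R))}\Big).\tag{2.1}$$
If $v\in H^1_0(G)$ and $q>1$, then
$$\|v\|_\infty+\|\nabla v\|_2\le C_q(\operatorname{diam}G)^{2-2/q}\|f\|_q.\tag{2.2}$$
Functions $f\in E_\Lambda$ have a Hölder norm on $\overline\Omega$ bounded by $C\Lambda\|f\|$, for $\Lambda\geq1$.

Finally, suppose that $|H|\le1$ and $\Delta H=m+\operatorname{div}E$ on a disc, with $m$ a measure. Representing $H$ by logarithmic potentials gives, on smaller discs and for small $|e|$,
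$$\|\nabla H(\cdot+e)-\nabla H\|_1\le C\big((1+\|m\|)\,|e|\log(1/|e|)+\|E\|_{3/2}\big).\tag{2.3}$$

### 2.2. Coordinates adapted to the coefficient

Let $u\in H^1$ be real. In an orthonormal basis whose first vector is $e_1=\nabla u/|\nabla u|$, write $Ae_1=(a_1,a_2)$ and set
$$A_u=\begin{pmatrix}a_1&a_2\\a_2&(1+a_2^2)/a_1\end{pmatrix}.$$
Put $A_u=I$ where $\nabla u=0$ and outside the domain of $u$. Then $A_u$ is uniformly elliptic, $\det A_u=1$, and $A_u\nabla u=A\nabla u$.

There is a quasiconformal homeomorphism $z=\chi(x)$ of the plane, fixing $0$ and $1$, which transforms the Dirichlet form of $A_u$ into that of the Laplacian. We call it *the map of $u$*, and we use the same letter for a function of $x$ and of $z$. These maps, their inverses and the compositions of two of them have the following properties, uniformly [5].

- They are quasisymmetric and locally Hölder continuous. The image of a disc or a square has area comparable to its squared diameter.
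- Their Jacobians $J$ satisfy $\langle J^{q_0}\rangle^{1/q_0}\le C\langle J\rangle$ on discs, for some $q_0>1$.

Hence a set of area $\epsilon$ in a fixed ball has image of area at most $C\epsilon^c$. Also, for some $p_0<\infty$ and every square $Q$,
$$\langle|f|\rangle_{\chi(Q)}\le C\langle|f|^{p_0}\rangle_Q^{1/p_0}.\tag{2.4}$$
We fix $q\in(1,3/2]$ with $q^3\le q_0$ and $2-2/q\le\alpha/2$, and denote its conjugate exponent by $q'$.

### 2.3. Admissible scales

Let $A$ be given on a fixed ball and extended by $I$. For a square $Q$ define, as in [4, 7], the symmetric matrix $\bar A(Q)$ by
$$\bar A(Q)p\cdot p=\min_{\phi\in H_0^1(Q)}\langle A(p+\nabla\phi)\cdot(p+\nabla\phi)\rangle_Q.$$
Then $K^{-1}\le\bar A(Q)\le K$, and the flux of the minimizer has mean $\bar A(Q)p$.

Divide $Q$ into $4^n$ equal squares $Q'$, and let $\operatorname{av}$ be the mean over them. Gluing minimizers gives $\bar A(Q)\le\operatorname{av}\bar A(Q')$. Therefore, with the Frobenius norm,
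$$\operatorname{av}|\bar A(Q')|^2-|\bar A(Q)|^2\ge\operatorname{av}|\bar A(Q')-\bar A(Q)|^2+c\,|\operatorname{av}\bar A(Q')-\bar A(Q)|.\tag{2.5}$$
We call $Q$ *$\delta$-good*, where $\delta=2^{-n}$, if the left side is at most $\delta^2$.

Let $Q_l(x)$ be the square of centre $x$ and side $2^{-l}$. The sequence $e_l=\int(|\bar A(Q_l(x))|^2-2)\,dx$, $l\ge0$, is bounded. The left side of (2.5) for $Q_l(x)$ has integral $e_{l+n}-e_l$, so the sequence is nondecreasing.

**Definition 2.1.** The number $k=2^j$ is *admissible* for $A$ if $e_{j+n}-e_{j-n}\le j^{-1/2}$ for $n=\lfloor j^{1/4}\rfloor$.

Summing over $j$, we see that
$$\text{at most }CJ^{3/4}\text{ integers }j\in[J/2,J]\text{ give a non admissible }k.\tag{2.6}$$

Let $\mathcal J$ be the rotation by $\pi/2$. On a good square, the conjugate of a solution is almost a solution.

**Lemma 2.1.** *Let $Q$ be $\delta$-good, $\|\nabla u\|_{L^2(Q)}\le1$ and $\|\nabla v-\mathcal JA\nabla u\|_{L^2(Q)}\le\delta$. Let $u_A,v_A$ be the $A$-harmonic functions with the boundary values of $u,v$. Then $\langle|u-u_A|^2+|v-v_A|^2\rangle_Q\le C\delta^c$.*

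*Proof.* We may take $Q$ of side one. Write $\bar A=\bar A(Q)$. Since $\|\operatorname{div}(A\nabla u)\|_{H^{-1}}\le\delta$, the assertion on $u$ is clear.

We use oscillating test functions [23]. For a unit vector $p$, let $\phi$ be obtained by gluing the minimizers on the squares $Q'$, and let $G=A(p+\nabla\phi)$. By (2.5) and Poincaré's inequality,
$$\|\phi\|_2+\|\operatorname{div}G\|_{H^{-1}}\le C\delta,\qquad\Big|\int(G-\bar Ap)\cdot\psi\Big|\le C\delta\|\psi\|_{H^1}.$$
Let $f$ be $u$ or $v_A$, minus its mean, and let $\varphi\in C_c^\infty(Q)$. Up to errors $O(\delta\|\varphi\|_{C^2})$,
$$\int\varphi A\nabla f\cdot p=\int\varphi\nabla f\cdot G=-\int f\nabla\varphi\cdot G=\int\varphi\bar A\nabla f\cdot p.$$
Since $\bar A\mathcal J\bar A=(\det\bar A)\mathcal J$, the function $y=v-v_A\in H^1_0(Q)$ satisfies
$$\Big|\int\bar A\nabla y\cdot\nabla\varphi\Big|\le C\delta\|\varphi\|_{C^3}.$$

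Let $\psi\in H^2\cap H_0^1$ solve $-\operatorname{div}(\bar A\nabla\psi)=y$. Cutting off and mollifying at scale $\epsilon$ gives $\varphi\in C_c^\infty(Q)$ with $\|\nabla(\psi-\varphi)\|_2\le C\epsilon^{1/4}$ and $\|\varphi\|_{C^3}\le C\epsilon^{-4}$. Thus $\|y\|_2^2\le C(\epsilon^{1/4}+\delta\epsilon^{-4})$. Take $\epsilon=\delta^{1/5}$. ∎

### 2.4. Inequalities that may fail where the gradient is small

The next lemma, proved in the Appendix, is in the spirit of Imbert and Silvestre [14]. Here, however, the right side is controlled only in $L^1$.

**Lemma 2.2.** *There is an absolute $c_0>0$ such that the following holds for small $\varepsilon$. Let $H\in W^{1,3/2}(D_4)$, $|H|\le1$, $\mu\ge0$ and*
$$\Delta H\ge-\mu-\varepsilon^{-c_0}1_{\mathcal F}+\operatorname{div}E,\qquad\|\mu\|_1\le\varepsilon^{-c_0},\qquad\|E\|_{3/2}+\int_{\mathcal F}|\nabla H|\le\varepsilon .$$

*(i) If $0\le\zeta\in C_c^2(D_1)$, then $\int H\Delta\zeta\ge-C\|\zeta\|_{C^2}\big(\|\mu\|_1+|\log\varepsilon|^{-1}\big)$.*

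*(ii) There is $\Phi\in H^2(D_2)$ with $|\Phi|\le1$, $\|H-\Phi\|_{W^{1,1}(D_2)}\le C\varepsilon^{c_0}$ and $\|\Delta\Phi\|_{L^1(D_2)}\le C(1+\|\mu\|_1)$.*

If the last hypothesis holds with $\varepsilon^2$ in place of $\varepsilon$, the lemma applies after rescaling on every disc of radius at least $4\varepsilon$.

Fix a smooth radial probability density $\varphi$, positive on $D_{1/2}$ and zero outside, and put $[H]_R=\int H(z_0+Rz)\varphi(z)\,dz$. Then
$$[H]_R-[H]_{R/2}=\int H(z_0+Rz)\,\Delta\zeta_0(z)\,dz,$$
where $\zeta_0\ge0$ is smooth and compactly supported, being a difference of two mollified logarithms. Thus (i) gives
$$[H]_{R/2}\le[H]_R+C\big(\mu(D(z_0,4R))+|\log\varepsilon|^{-1}\big),\qquad R\ge\varepsilon.\tag{2.7}$$

## 3. The estimate for a scalar function

If $u$ is harmonic, then $\log|\nabla u|$ is subharmonic. We need a stable form of this fact.

Let $u\in H^1$ and $b>0$ be real continuous functions on a closed disc, let $w=|u|+b$, and let $d_0>0$ be small. All assertions are made on a smaller concentric disc. The function
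$$d(z)=\sup\{R\le d_0:\operatorname{osc}_{D(z,R)}\log w\le1\}$$
is positive and 1-Lipschitz. Choose points $z_j$, $j\geq1$, and put $d_j=d(z_j)$, so that the discs $D_j=D(z_j,d_j/50)$ have bounded overlap and carry a smooth partition of unity $\phi_j$ with $|\nabla^i\phi_j|\le C_id_j^{-i}$.

Let $u_D$ be the harmonic extension of $u|_{\partial D}$. With a small absolute constant $\eta_0$ chosen below, set
$$\Theta(D)=\sup_D|u-u_D|+\|\nabla(u-u_D)\|_{L^2(D)}+\big(\operatorname{osc}_Db-\eta_0\sup_Db\big)_+,$$
$$\eta(D)=\min\Big\{1,\frac{\Theta(D)}{\sup_{2D}w}\Big\}.$$
Let $\eta_j$ be the supremum of $\eta(D)$ over the discs containing $z_j$ with radius in $[d_j/2,10d_j]$, and put
$$\mu=\sum_j\eta_j^2d_j^{-2}1_{10D_j}.$$

**Proposition 3.1.** *There are smooth functions $u^\sharp,H$ and a smooth vector field $E$ such that, with $g=\partial_zu^\sharp$,*
$$H=\log(w/d)+O(1),\qquad|\nabla H|\le C/d,\qquad|u^\sharp|+d|g|+d^2|\nabla g|\le Cw,\tag{3.1}$$
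$$|E|^2+(d/w)^2|\bar\partial g|^2\le C\mu,\tag{3.2}$$
$$\Delta H-\operatorname{div}E\ge\frac c{d^2}1_{\{d|g|\le cw\}}-C\mu-\frac C{d_0^2}1_{\{d\ge d_0/4\}}.\tag{3.3}$$

*Proof.* We choose small constants $\beta\gg\beta'\gg\eta_0$, in this order.

*Step 1: smoothing.* Let $u_j$ be the harmonic extension of $u$ in $D(z_j,d_j/2)$, and let $\epsilon_j=\sup|u-u_j|+\operatorname{osc}b$ on that disc. Define
$$u^\sharp=\sum\phi_ju_j,\qquad b^\sharp=\sum\phi_j(b(z_j)+\epsilon_j),\qquad w^\sharp=|(u^\sharp,b^\sharp)|.$$
Since $w\le|u^\sharp|+b^\sharp\le Cw$, we have $w^\sharp\approx w$. Put $\eta(z)=\max\{\eta_j:z\in D_j\}$. Interior estimates for $u_j$ and $u_i-u_j$ give the last bound in (3.1), together with
$$\begin{aligned}|u-u^\sharp|+d^2|\Delta u^\sharp|&\le C\eta w,\\|b-b^\sharp|+d|\nabla b^\sharp|+d^2|\nabla^2b^\sharp|&\le C(\eta+\eta_0)w.\end{aligned}\tag{3.4}$$

*Step 2: marked points.* Call $z$ *marked* if $d|g|\ge\beta w^\sharp$, or $\eta\ge\eta_0$, or $d\ge d_0/2$ at $z$.

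Every $z$ has a marked point within distance $4d(z)$. Indeed, let $y$ minimize $d(y)+|y-z|/4$. The closed disc $\overline D(y,d(y))$ lies in $\overline D(z,4d(z))$, and $d\ge\frac34d(y)$ on it. If it had no marked point, (3.4) would give $\operatorname{osc}\log w\le C\beta<1$ there. Since also $d(y)<d_0$, this contradicts the definition of $d(y)$.

Write $d=d(z)$ and let $a$ be such a marked point. We claim that $D(z,100d)$ contains a marked point outside $D(a,d/1000)$. Suppose not. Then $d<d_0$, and the annulus $\{d/10\le|y-a|\le10d\}$ has no marked point. By the previous paragraph, $d(y)\ge d/50$ on it. Hence $u$ and $b$ differ there from constants $u_*,b_*$ by at most $C\beta w_*$, where $w_*=|u_*|+b_*$.

The disc $D=D(a,5d)$ contains $D(z,d)$, on which $\log w$ has oscillation one. Thus
$$X:=\sup_D(|u-u_*|+|b-b_*|)\ge w_*/3,\qquad\sup_{2D}w\le5X.$$
By the maximum principle $|u_D-u_*|\le C\beta w_*$, so $\Theta(D)\ge X/2$ and $\eta(D)\ge1/10$. A disc $D_j$ containing $z$ is then entirely marked, a contradiction.

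*Step 3: the Hardy-type term.* Let $\mathcal P$ be a maximal set of marked points with $|a-a'|\ge\beta\min(d(a),d(a'))$. Let $\varrho_0$ be the hyperbolic density of $\mathbb C\setminus\mathcal P$, so that $\Delta\log\varrho_0=\varrho_0^2$; see [1]. Comparison with a twice punctured plane and Step 2 give $\varrho_0\ge c/d$. Comparison with a disc gives $\varrho_0\le2/\operatorname{dist}(\cdot,\mathcal P)$.

Call the disjoint discs $D(a,c\beta d(a))$, $a\in\mathcal P$, *cores*. In each core, join $\log\varrho_0$ to the constant $-\log d(a)$ by a cut-off function. Interior elliptic estimates show that the resulting function $\varrho$ satisfies, with constants depending on $\beta$,
$$\varrho\approx1/d,\qquad|\nabla^i\log\varrho|\le Cd^{-i}\ (i=1,2),\qquad\Delta\log\varrho=\varrho^2\text{ off the cores}.$$
On a core whose centre satisfies $d|g|\ge\beta w^\sharp$, we have $d|g|\ge\beta w^\sharp/4$.

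Set $\Xi=\log(\beta'w^\sharp\varrho)$ and $Y=\log|g|-\Xi$. For small $\beta'$, the set $\{Y\le1\}$ misses the cores just described. At its points outside all cores with $\eta<\eta_0$, (3.4) gives
$$\Delta\Xi\ge\varrho^2-4|g|^2/(w^\sharp)^2-C\eta_0/d^2\ge c/d^2.$$
At its remaining points $|\Delta\Xi|\le C/d^2$, and either $d^{-2}\le C\mu$ or $d\ge d_0/4$.

*Step 4: conclusion.* Let $\Upsilon$ be smooth and convex, with $\Upsilon(y)=0$ for $y\le-1$ and $\Upsilon(y)=y$ for $y\ge1$. Put $H=\Xi+\Upsilon(Y)$. Where $g\ne0$ we have $\Delta\log|g|=\operatorname{div}E_0$, with $E_0=2\bar\partial g/g$ viewed as a vector. With $E=\Upsilon'(Y)E_0$,
$$\Delta H-\operatorname{div}E=(1-\Upsilon')\Delta\Xi+\Upsilon''\big(|\nabla Y|^2-\nabla Y\cdot E_0\big)\ge(1-\Upsilon')\Delta\Xi-\tfrac14\Upsilon''|E_0|^2 .$$
On $\{Y\ge-1\}$ we have $|g|\approx w/d$, and so $|E_0|^2\le C\mu$. All the assertions follow. ∎

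When $\mu$ is not too large, $u$ looks like a single exponential near most points where $H$ is steep.

**Lemma 3.2.** *Let $k$ be large, $|H|\le Ck$, $k^{-0.52}\le d_0\le k^{-1/2}$ and $\|\mu\|_1\le k^{1.04}$. Outside a set of area $k^{-c}$ the following hold.*

*(i) $|H-\log w|\le C\log k$.*

*(ii) Suppose that $k^{0.99}\le|\nabla H(z)|\le k^{1.01}$, and let $S\ni z$ belong to a fixed grid of squares of side $k^{-0.96}$. There is a function $\Psi=ae^{\xi z}$, depending only on $S$, with $|\xi|\approx|\nabla H(z)|$, such that on every disc $D\subset2S$ of radius $1/|\xi|$,*
$$\sup_D|u-\operatorname{Re}\Psi|+\|\nabla(u-\operatorname{Re}\Psi)\|_{L^2(D)}\le k^{-0.1}\inf_D|\Psi|,\tag{3.5}$$
$$w\le C|\Psi|,\qquad\langle(|\Psi|/w)^{1/4}\rangle_D\le C.\tag{3.6}$$

*Proof.* Let $m=\Delta H-\operatorname{div}E$. Testing with a cut-off function and using (3.3), we get $\|m\|_1\le Ck^{1.04}$ locally. Put $R=k^{-0.9}$. By (2.3) and Fubini's theorem, all $z$ outside a set of area $Ck^{-0.1}$ satisfy
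$$\int_{D(z,10R)}(\mu+|m|)\le k^{-0.6},\qquad\langle|\nabla H-\nabla H(z)|\rangle_{D(z,10R)}\le k^{0.7}.$$
If $d(z)\ge R$, then (3.1) gives (i), and (ii) is vacuous. Assume $d(z)<R$.

On $D(z,R)$ we have $|g|\approx w/d$. Otherwise, by (3.1), the first term on the right of (3.3) would be present on a disc of radius $cd$ and would have integral at least $c$. In particular $g\neq0$ there. By (3.2),
$$\log g=\Gamma+p,$$
with $\Gamma$ holomorphic, $p$ of mean zero and $\|\nabla p\|_2\le Ck^{-0.3}$. Trudinger's inequality gives $\langle|e^{\pm p}-1|^4\rangle^{1/4}\le k^{-0.2}$ on subdiscs of radius at least $k^{-3}$.

The harmonic function $\operatorname{Re}\Gamma$ differs from an affine function by $O(1)$ in the mean. Hence, on $D(z,R/2)$,
$$|\Gamma''|\le CR^{-2},\qquad|\Gamma'|=|\nabla H(z)|+O(1/R),\qquad|\Gamma'|\le k^2.$$
By Morrey's inequality, on discs of radius $k^{-3}$ the function $u^\sharp$ differs from a nonconstant affine function by at most $Ck^{-0.2}$ times its oscillation. So $w\ge c|u^\sharp|\ge k^{-4}|g|$, and hence $d\ge ck^{-4}$, outside a fraction $k^{-0.1}$ of $D(z,R/4)$. A covering argument proves (i).

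In the situation of (ii), $\Gamma$ is affine on $3S$ up to $Ck^{-0.12}$. Choose $\Psi$ so that $\xi\Psi/2$ is the exponential of this affine function. On discs of radius $1/|\xi|$, the oscillation of $u^\sharp-\operatorname{Re}\Psi$ and the $L^2$ norm of its gradient are at most $Ck^{-0.12}|\Psi|$.

Follow a chain of $k^{0.01}$ such discs in the direction in which $|\Psi|$ decays. The errors form a geometric series. On the last disc, the mean of $|u^\sharp|\le C|g|$ is negligible compared with the initial value of $|\Psi|$. Thus $|u^\sharp-\operatorname{Re}\Psi|\le Ck^{-0.12}|\Psi|$.

Since $|g|$ has comparable values on each $D(y,d(y)/2)$, we have $d\le C/|\xi|$. It follows that $w(y)\le C\|g\|_{L^2(D(y,d(y)/2))}\le C|\Psi(y)|$. Moreover $\sum\eta_j^2\le Ck^{-0.6}$ here, so the definition of $\Theta$ allows us to replace $u^\sharp$ by $u$. This proves (3.5).

Finally, rescale so that $|\xi|=1$ and $|\Psi|\approx1$ on $D$. Testing $\Delta|u^\sharp|^{3/2}$ with a cut-off function gives
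$$\int_D|g|^2|u^\sharp|^{-1/2}\le C+C\int_{2D}|\bar\partial g|\le C.$$
As $\int_D|g|^{-2}\le C$, the Cauchy–Schwarz inequality gives (3.6). ∎

## 4. Three-ball inequality for systems with non smooth coefficients

In this section $A,\rho$ satisfy the bounds of Hypothesis 1.1 on a ball $B_N$ centred at the origin, and
$$P=\operatorname{div}(A\nabla\cdot)+\lambda\rho,\qquad\lambda\in\mathbb R.$$

**Theorem 4.1.** *There are positive constants $N,k_0,\gamma_0,a_0,\vartheta$, depending only on $K$, with the following property. Let $k=2^j\ge k_0$ and $|\lambda|\le k^{1+\gamma_0}$. Let $U\in H^1(B_N;\mathbb R^n)$, with $n$ arbitrary, satisfy*
$$|PU|\le s(|U|+e^{-k})\ \text{ and }\ |U|\le1\ \text{ in }B_N,\qquad|U|\le e^{-k}\text{ in }B_1.$$
*Assume that either*

*(a) $s=\vartheta k$, or*

*(b) $s=k(\log k)^{a_0}$ and $k$ is admissible for $A$.*

*Then $|U|\le e^{-\vartheta k}$ in $B_3$.*

In the proof the working region is reduced a bounded number of times. By uniform quasisymmetry, $N$ can be fixed first, so large that all the discs used below lie in the last region. The symbol $o(1)$ refers to $k\to\infty$.

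### 4.1. Random projections

Set $W=|U|+e^{-k}$, $R_0=k^{-(1+\gamma_0)/2}$ and
$$r(x)=\sup\{r\le R_0:\operatorname{osc}_{B(x,r)}\log W\le1\},\qquad b=e^{-k}+sr^2W\le2W.$$
The function $r$ is 1-Lipschitz. Applying (2.1) to the scalar projections of $U$ gives
$$\operatorname{osc}_{B(x,r')}W\le C(r'/R)^\alpha\sup_{B(x,R)}W,\qquad r'\le R\le R_0.\tag{4.1}$$

We allow additional components. Let $V=(U,U')$ be a finite-dimensional vector function with
$$|PV|\le s\varsigma W,\qquad\varsigma\ge1,\qquad\|\varsigma\|_{q_0}\le C.\tag{4.2}$$
We also assume that $|U'|\le k^C$, and that $|U'|\le kW$ outside a set of area $k^{-c}$. The choice $V=U$ is allowed.

Let $X$ be a standard Gaussian vector, and put $u=X\cdot V$ and $w=|u|+b$. Consider the balls $B$ of dyadic radius $R\le R_0$ centred in $(R/4)\mathbb Z^2$. With a large constant $C_\flat$ fixed in the proof of Lemma 4.3, define
$$S_B=R^{2-2/q}\|Pu\|_{L^q(B)}+\sup_B\big(sr^2W1_{\{r\le C_\flat R\}}\big),\qquad\eta_B=\min\Big\{1,\frac{S_B}{\sup_{2B}w}\Big\}.$$
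Let $\sigma(x,R)$ be the supremum, over $x',x''\in B(x,R/2)$, of the square root of the least eigenvalue of the covariance matrix of $(u(x'),u(x''))$. Put
$$\pi(x)=\sum_{R\le R_0\text{ dyadic}}\min\Big\{\Big(\frac{r(x)}R\Big)^\alpha,\Big(\frac R{r(x)}\Big)^2,\frac{sR^2W(x)}{\sigma(x,R)}\Big\}^{q-1}\le C.$$

**Lemma 4.2.** *For every open set $G\subset B_{N/2}$, we have $\mathbb E\sum_{2B\subset G}\eta_B^2\le Cs\|\pi\|_{L^{q'}(G)}$.*

*Proof.* Write $\bar S=(\mathbb ES_B^2)^{1/2}$ and $W_B=\sup_{2B}W$. Fix $x\in\frac32B$ and let $\sigma=\sigma(x,R)$.

Let $Z_1$ be the normalized value of $u$ at a point of maximal variance in $\overline{2B}$. Given $Z_1$, some other value of $u$ in $2B$ has standard deviation at least $\sigma/2$. Hence there is a standard Gaussian variable $Z_2$, independent of $Z_1$, with
$$\sup_{2B}w\ge c\big(W_B\min(1,|Z_1|)+\sigma|Z_2|+b(x)\big).$$
When $W_B\le2e^{-k}$ we have used $b\ge e^{-k}$.

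Since $S_B$ is a seminorm of $X$ plus a constant, $S_B\le S'+C\bar S(|Z_1|+|Z_2|)$, where $S'$ is independent of $(Z_1,Z_2)$ and $\mathbb ES'^2\le\bar S^2$. For $a,y>0$,
$$\mathbb E\min\Big\{1,\frac{a(1+|Z_1|)}{\min(1,|Z_1|)+y}\Big\}^2\le Ca\min\{1,a/y\}.$$
Integrating first in $Z_1$ and then using $\mathbb E|Z_2|^{-1/2}<\infty$, we obtain
$$\mathbb E\eta_B^2\le C\frac{\bar S}{W_B}\min\Big\{1,\frac{\bar S}{b(x)+\sigma}\Big\}^{1/2}.\tag{4.3}$$

Let $\varsigma_*=(\mathcal M\varsigma^q)^{1/q}$. By (4.2) and Minkowski's inequality, $\bar S\le Cs\varsigma_*(x)R^2W_B$. For a second bound, cover $B$ by balls of radius $\min(r,R)/10$ with bounded overlap. On each of them $W$ is essentially constant, so
$$\bar S\le Cs\int_{\frac32B}\varsigma_*W\,(1+R/r)^{2-2/q}.$$
By (4.1) and the definition of $r$, we have $W/W_B\le C(1+R/r)^{-\alpha}$ on $\frac32B$. Thus
$$\bar S/W_B\le Cs\int_{\frac32B}\varsigma_*(W/W_B)^{1/2}.$$

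Insert both bounds in (4.3), which holds for every $x\in\frac32B$, and lower its exponent $1/2$ to $q-1$. This gives
$$\mathbb E\eta_B^2\le Cs\int_{\frac32B}\varsigma_*^q\min\Big\{\frac W{W_B},\frac{sR^2W}{sr^2W+\sigma(x,R)}\Big\}^{q-1}dx.$$
Sum over $B$ and apply Hölder's inequality, using $\|\varsigma_*^q\|_q\le C$. ∎

Let $\chi$ be the map of $u$. Apply Proposition 3.1 to $u,b$ in the $z$-plane, with $d_0=k^{-1/2-\gamma}$. Here $\gamma\le0.02$ will be chosen small, and $\gamma_0=2\gamma(q-1)/(q+1)$.

**Lemma 4.3.** *Fix $x_0\in B_3$ and an open set $G\subset B_{N/2}$, and put $z_0=\chi(x_0)$. With probability at least $1/2$ the following hold.*

*(i) $|H|\le C_*k$ and $\log W(x_0)\le H(z_0)+C$. Outside a set of area $k^{-c}$, $|H-\log W|\le C\log k$.*

*(ii) $\|\mu\|_1\le Cs$, and $\mu(D(z_0,R))\le CsR^c$ for $R\ge d(z_0)$.*

*(iii) $\mu(\chi(G'))\le Cs\|\pi\|_{L^{q'}(G)}+Ck^{1-\gamma_0}$, where $G'=\{\operatorname{dist}(\cdot,\mathbb R^2\setminus G)>k^{-c}\}$.*

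*Proof.* Let $D$ be a disc occurring in the definition of $\eta_j$, and let $R'=\operatorname{diam}\chi^{-1}(D)$. Suppose that $R'\le R_0$. Cover $\chi^{-1}(D)$ by boundedly many of our balls, with radius comparable to $R'$ and with $2B\subset\chi^{-1}(2D)$.

In $\chi^{-1}(D)$ we have $\operatorname{div}(A_u\nabla(u-u_D))=Pu-\lambda\rho u$, so (2.2) controls the first two terms of $\Theta(D)$. By (4.1), the third term vanishes unless $r\le CR'$ throughout $\chi^{-1}(D)$. This fixes $C_\flat$, and we get
$$\eta(D)\le C\sum\eta_B+C\min\{1,k^{1+\gamma_0}R'^2\}.$$
For $R'>R_0$ this is trivially true without the sum. Each ball is used for boundedly many $j$.

Let $J$ be the Jacobian of $\chi^{-1}$. Since $R'^2\le Cd_j^2\mathcal MJ$ on $10D_j$, the last term contributes to $\mu$ at most
$$Ck^{(1+\gamma_0)q}d_0^{2q-2}(\mathcal MJ)^q=Ck^{1-\gamma_0}(\mathcal MJ)^q,$$
and $(\mathcal MJ)^q$ is bounded in $L^q$.

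Lemma 4.2 and Markov's inequality now give (iii) and the first part of (ii). For the second part, apply Lemma 4.2 to the balls $B(x_0,2^{-i})$ and sum with the weights $2^{i/q'}$. Then use that $d\le2R$ on $D(z_0,R)$, together with the Hölder continuity of $\chi^{-1}$.

With high probability $w$ has Hölder norm at most $k^C$, by elliptic regularity. As $w\ge e^{-k}$, it follows that $d\ge e^{-Ck}$ and $|H|\le C_*k$. For each $x$, $\mathbb P(w(x)\le\epsilon W(x))\le C\epsilon$ and $\mathbb Ew(x)\le C(W+|U'|)(x)$. These facts, (3.1) and Lemma 3.2(i) complete the proof of (i). ∎

### 4.2. Proof of Theorem 4.1 when (a) holds

Take a realization as in Lemma 4.3 and put $\tilde H=H/(C_*k)$. By Proposition 3.1, for small $\gamma$, Lemma 2.2 and (2.7) apply to $\tilde H$ with $\varepsilon=k^{-1/5}$ and $\mathcal F=\{d\ge d_0/4\}$.

For $d(z_0)\le R\le k^{-2\gamma}$ we use (3.2) and (3.3) directly:
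$$[H]_{R/2}\le[H]_R+C\big(sR^c+(sR^c)^{1/2}+k^{1+2\gamma}R^2\big).$$
The errors sum to $o(k)$ over dyadic $R$. Also $[H]_R=H(z_0)+O(1)$ for $R\le d(z_0)$. For the $O(\gamma\log k)$ dyadic radii above $k^{-2\gamma}$ we use (2.7). Altogether,
$$\tilde H(z_0)\le[\tilde H]_R+C\frac skR^c+C\gamma+o(1),\qquad k^{-2\gamma}\le R\le R_1.\tag{4.4}$$
Here $R_1$ is a fixed radius with $\chi(B_3)\subset D(z_0,R_1/4)$.

Since $W\le2$ everywhere and $W\le2e^{-k}$ on $B_1$, Lemma 4.3(i) gives
$$[\tilde H]_{R_1}\le-c_1,\tag{4.5}$$
with $c_1>0$ independent of $\gamma$. Fix $\gamma$ so that $C\gamma\le c_1/4$ in (4.4). Both (4.4) and (4.5) are valid in case (b) as well.

In case (a), take $R=R_1$ and $\vartheta$ small. Then $\tilde H(z_0)\le-c_1/4$, and Lemma 4.3(i) gives $W(x_0)\le e^{-\vartheta k}$. Since $x_0\in B_3$ is arbitrary, this case is proved. ∎

### 4.3. Proof of Theorem 4.1 when (b) holds

We shall add components $U'$ which make $\sigma$ large and hence $\pi$ small. They are provided by a dead core argument for an obstacle problem.

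**Lemma 4.4.** *Let $\tau$ be small and let $\Pi$ be a square of side $\tau^{-2}$. On $2\Pi$, let $\tilde P=\operatorname{div}(\tilde A\nabla\cdot)+\tilde c$ be real, symmetric and uniformly elliptic, with $\|\tilde c\|_q\le\tau^{10}$. Let $\Psi=ae^{\xi z}$, with $a\neq0$ and $|\xi|=1$, and let $W>0$ be continuous. Suppose that on each disc $D$ of radius $2$ centred in $\Pi$,*
$$\langle(|\Psi|/W)^{1/8}\rangle_D\le\tau^{-1/48},\qquad|\Psi-\psi|\le\tau|\Psi|\ \text{ for some solution of }\tilde P\psi=0.$$
*Then there is a complex function $Z\in H^1$, compactly supported in $\Pi$, with $|\tilde PZ|\le2\tau^{1/2}W$ and $|Z|\le2|\Psi|$. Moreover, $|Z-\Psi|\le C\tau|\Psi|$ at distance at least $2/\tau$ from $\partial\Pi$.*

*Proof.* We construct the real part, still denoted by $Z$. The imaginary part is obtained in the same way. Let $0\le\phi\le1$ be a cut-off function with $|\nabla\phi|\le\tau$, vanishing within distance $10$ of $\partial\Pi$ and equal to one beyond distance $2/\tau$. Put $y=\phi\operatorname{Re}\Psi$ and $M=\tau^{1/2}W$. For $t\in[0,1]$, let $Z_t\in H^1_0(\Pi)$ minimize the strictly convex functional
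$$\int\tfrac12(\tilde A\nabla Z\cdot\nabla Z-\tilde cZ^2)+M|Z-ty|.$$
Then $\tilde PZ_t\in M\operatorname{sgn}(Z_t-ty)$. By uniqueness and Hölder estimates,
$$F(t)=\sup\frac{|Z_t-ty|}{\tau|\Psi|}$$
is continuous, and $F(0)=0$. We show that $F(t)\le\tau^{-1/6}$ implies $F(t)\le C$.

Fix $z\in\Pi$ and normalize so that $|\Psi(z)|=1$. On $D(z,2)$ there is a solution $y_+$ with $ty\le y_+\le ty+C\tau$, obtained by adding a small positive solution to $t\phi(z)\operatorname{Re}\psi$. Near $\partial\Pi$ take $y_+=0$ and extend $Z_t$ by zero. Then $v=(Z_t-y_+)_+$ satisfies $\tilde Pv\ge M1_{\{v>0\}}$.

Put $a_R=\tau^{-2/3}\sup_{D(z,R)}v$ and $O_R=\{v>0\}\cap D(z,R/2)$. Caccioppoli's inequality gives $\int_{O_R}M\le C\tau^{2/3}a_R$. Hence
$$|O_R|\le\Big(\int_{O_R}M\Big)^{1/9}\Big(\int_{D(z,2)} M^{-1/8}\Big)^{8/9}\le Ca_R^{1/9}.$$
The local maximum principle then gives $a_{R/4}\le CR^{-1}a_R^{19/18}$. Since $a_2\le C\tau^{1/6}$, iteration yields $v(z)=0$.

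The lower bound is symmetric. Thus $F(1)\le C$, and $Z_1$ vanishes near $\partial\Pi$. ∎

We now complete the proof of the theorem. Set
$$\kappa=k/s=(\log k)^{-a_0},\qquad\theta=\kappa^{m_0},\qquad\ell=\theta^{m_1},\qquad\tau=\theta^{m_2},\qquad\delta\approx\tau^{m_3},$$
with $\delta$ a power of $2$. The large constants $m_0,\dots,m_3$ are chosen in this order, and $a_0\le1/4$ is chosen last.

**Step 1: a first projection.** Apply Lemma 4.3 with $V=U$. Denote the resulting objects by $u',w',\chi',H'$, and put $R_2=\theta^3/k$. By Markov's inequality we can also arrange that $\int(w'/W)^{100p_0}dx\le C$, and that
$$\sup_{B(x,R_2)}W\le\theta^{-1}\sup_{B(x,R_2)}w'\quad\text{outside a set of area }C\theta.\tag{4.6}$$
This realization is fixed from now on. In Steps 1 and 2 we work in the coordinates $\chi'$, unless otherwise stated.

Let $\Phi'$ be given by Lemma 2.2(ii) for $H'/(C_*k)$, so that $\|\Delta\Phi'\|_1\le C/\kappa$. Take a grid of squares $Q$ of side $\ell$, and put $p_Q=\langle\nabla\Phi'\rangle_{10Q}$. By (2.3), the numbers
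$$\ell\,\langle|\nabla\Phi'-p_Q|\rangle_{10Q}+\int_{10Q}|\Delta\Phi'|$$
have sum at most $C\kappa^{-1}\log(1/\ell)\le1/\theta$. Call $Q$ *typical* if its number is at most $\theta^{-2}\ell^2$. The other squares have total area at most $\theta$.

Call $Q$ *flat* if it is typical and $|p_Q|\le\theta^{-3}\ell$. On a flat square, potential estimates give
$$\langle|\Phi'-c_Q|^{p_0}\rangle_{9Q}^{1/p_0}\le C\theta^{-3}\ell^2\tag{4.7}$$
for some constant $c_Q$. On a typical square that is not flat, $|\nabla\Phi'|\ge\theta^{-3}\ell/2$ outside a fraction $C\theta$ of its area.

Consequently, outside the flat squares and a set of area $C\theta^c$, the point $z=\chi'(x)$ lies in a square $S$ of Lemma 3.2(ii), and
$$\ell k\le|\xi|\le\theta^{-2}k,\qquad\theta|x-x'|\le|\chi'(x)-\chi'(x')|\le\theta^{-1}|x-x'|\tag{4.8}$$
for all $x'$ in the working region. The last two inequalities hold wherever the maximal functions of both Jacobians are at most $1/\theta$.

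**Step 2: the additional components.** Tile each such $S$ by squares $\Pi$ of side $\tau^{-2}/|\xi|$. Retain those with the following properties.

- $3\Pi\subset S$, and $\Pi$ contains a point satisfying (4.8).
- $\langle(w'/W)^{100}\rangle_{2\Pi}\le1/\tau$.
- Every disc of radius $1/|\xi|$ in $2\Pi$ contains a point $\chi'(x)$ such that all the squares $Q_l(x)$ with side in $[\tau^C/k,\tau^{-C}/k]$ are $\delta$-good.

The last condition involves $O(\log\log k)$ values of $l$, all within $O(\log\log k)$ of $j$. Since $k$ is admissible, the points $x$ at which one of these squares is not good have area at most
$$C\delta^{-2}(\log\log k)\,j^{-1/2}\le j^{-1/4}.$$
The squares $\Pi$ rejected for this reason have total area at most $C\tau^{-4}j^{-c}\le\theta$, if $a_0$ is small. Thus the retained squares cover the complement of the flat squares, up to area $C\theta^c$.

Each retained square satisfies the hypotheses of Lemma 4.4, after transforming $P$ by $\chi'$ and dilating by $|\xi|$. Indeed, the potential has $L^q$ norm at most $k^{-1/2}$. The bound on $|\Psi|/W$ follows from (3.6) and the second condition above.

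It remains to approximate $\Psi$ by solutions. In the $x$-plane,
$$\nabla\operatorname{Im}\Psi-\mathcal JA\nabla\operatorname{Re}\Psi=\mathcal J(A_{u'}-A)\nabla(\operatorname{Re}\Psi-u'),$$
which is small by (3.5). By (4.8) and quasisymmetry, the preimage of each disc of radius $2/|\xi|$ centred in $\Pi$ lies in the middle half of a $\delta$-good square of comparable size. Lemma 2.1 and Hölder continuity then approximate $\Psi$ on this preimage by an $A$-harmonic function, with uniform relative error $C\delta^c$. Correcting for the potential costs $Ck^{-1/2}$. For large $m_3$, the total error is at most $\tau$.

Let $Z_\Pi$ be the function given by Lemma 4.4, and put
$$\bar J_\Pi=\frac{|\Pi|}{|\chi'^{-1}(\Pi)|},\qquad c_\Pi=\frac{s}{\tau^{1/2}|\xi|^2\bar J_\Pi}.$$
Let $U'$ consist of the real and imaginary parts of all the functions $c_\Pi Z_\Pi$. Then (4.2) holds with
$$\varsigma=1+2\sum_\Pi1_{\chi'^{-1}(\Pi)}\,J_{\chi'}/\bar J_\Pi,$$
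by the reverse Hölder inequality. The bounds required of $|U'|$ follow from $c_\Pi\le k^{-1/2}$, from (3.5), and from the bound on $|\Psi|/W$.

**Step 3: the gain.** In this step the exponents $C$ do not depend on $m_2$. Discard a further set of area $C\theta^c$. By (3.6) and (4.6), each remaining $x$ satisfies (4.8), has image at distance at least $3/(\tau|\xi|)$ from $\partial\Pi$, and satisfies
$$W(x)\ge\theta^C|\Psi(x)|,\qquad\sup_{B(x,R_2)}W\le\theta^{-C}|\Psi(x)|.$$

By (4.1), $r(x)\ge\theta^C/k$. We also have $r(x)\le\theta^{-C}/k$. Otherwise $W\le\theta^{-C}|\Psi(x)|$ on a disc of radius $1/(\theta|\xi|)$ around $\chi'(x)$. On this disc $|\Psi|$ grows by the factor $e^{1/\theta}$, which contradicts the bound on $|\Psi|/W$.

Let $R\in[\theta r(x),r(x)/\theta]$. The ball $B(x,R/2)$ contains a point $x'$ with $\Psi(x')=e^{i\theta^C}\Psi(x)$. Since $Z_\Pi=\Psi(1+O(\tau))$ at $x$ and $x'$, for large $m_2$ we get
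$$\sigma(x,R)\ge c_\Pi\theta^C|\Psi(x)|\ge\tau^{-1/2}\theta^CsR^2W(x)\ge\theta^{-1}sR^2W(x).$$
The other values of $R$ contribute at most $C\theta^c$ to $\pi(x)$. Hence $\pi(x)\le C\theta^c$.

Let $G$ be the complement, in the working region of the $x$-plane, of the preimages of the closed flat squares. For large $m_0$ we have proved that $\|\pi\|_{L^{q'}(G)}\le\kappa^2$. Apply Lemma 4.3 with $V=(U,U')$ and this $G$. The new $H,\mu,\chi$ satisfy (4.4), (4.5) and
$$\mu(\chi(G'))\le C\kappa k.\tag{4.9}$$

**Step 4: the flat squares.** In this step the constants do not depend on $m_1$. Let $\Phi$ be given by Lemma 2.2(ii) for the new $\tilde H$, and put $m=\Delta\Phi$, so that $\|m\|_1\le C/\kappa$. As functions of $x$, both $\Phi$ and $\Phi'$ are within $k^{-c}$ of $\log W/(C_*k)$ in $L^1$.

Let $\mathcal T=\chi\circ\chi'^{-1}$. For the squares of the grid, put $d_Q=\operatorname{diam}\mathcal T(Q)\in[\ell^C,\ell^c]$. Take a partition of unity $\zeta_Q$, supported in $\mathcal T(2Q)$ and smooth at scale $d_Q$, and put $m_Q=\int\zeta_Qm$. Taking gradients of logarithmic potentials, we can write
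$$m=\sum_Q\frac{m_Q}{|\mathcal T(Q)|}1_{\mathcal T(Q)}+\operatorname{div}E_1,\qquad\|E_1\|_{3/2}\le C\kappa^{-1}\max d_Q^{1/3}.$$

Suppose first that $5Q$ meets no flat square. Split $\zeta_Q$ into boundedly many pieces with smaller supports, and apply Lemma 2.2(i) to $\tilde H$. This gives
$$m_Q\ge-C\big(\mu(\mathcal T(3Q))/k+1/\log k\big).$$
By (4.9), the negative parts of these numbers sum to at most $C\kappa+C\ell^{-2}/\log k\le C\kappa$.

Suppose now that $5Q$ meets a flat square, and let $\mathcal F$ be the union of all such sets $\mathcal T(Q)$. By (4.7) and (2.4), the mean oscillation of $\Phi$ on $\mathcal T(2Q)$ is at most $C\theta^{-3}\ell^2$. Therefore
$$|m_Q|\le C\theta^{-3}\ell^2,\qquad\int_{\mathcal T(Q)}|\nabla\Phi|\le Cd_Q\Big(\theta^{-3}\ell^2+\int_{\mathcal T(2Q)}|m|\Big).$$
For large $C_1$, the squares with $|\mathcal T(Q)|\le\theta^{C_1}\ell^2$ have total area at most $\theta^4$. Those of the present kind therefore contribute at most $C\theta$ to $\sum|m_Q|$. We have shown that
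$$\Delta\Phi\ge-\mu_1-\theta^{-C}1_{\mathcal F}+\operatorname{div}E_1,$$
$$\|\mu_1\|_1\le C\kappa,\qquad\|E_1\|_{3/2}+\int_{\mathcal F}|\nabla\Phi|\le\theta^{-C}\ell^c.$$

For large $m_1$, (2.7) thus applies to $\Phi$ with $\varepsilon=\ell^{c/4}$. Choose $R\approx\kappa^{C}$, with $R_1/R$ a power of $2$, so that $\kappa^{-1}R^c=o(1)$ in (4.4). Increase $m_1$ so that $R\ge\varepsilon$. Summing (2.7) between $R$ and $R_1$, and using (4.5), we find
$$[\tilde H]_R\le-c_1+C\log\frac1\kappa\Big(\kappa+\frac1{\log(1/\ell)}\Big)+o(1)\le-c_1+\frac C{m_1}+o(1).$$
For large $m_1$, (4.4) gives $\tilde H(z_0)\le-c_1/4$. The conclusion follows as in case (a). ∎

## 5. Observability inequalities and application to null controllability

In this section the constants may also depend on $\Omega$ and $\omega$.

**Proposition 5.1.** *Assume Hypothesis 1.1. There are $a,C>0$ such that, for large $\Lambda$ and $T_\Lambda=C(\log\Lambda)^{-1-a}$,*
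$$\|f\|^2\le e^{C\Lambda T_\Lambda}\int_0^{T_\Lambda}\|e^{-t\mathcal L}f\|^2_{L^2(\omega)}\,dt,\qquad f\in E_\Lambda.$$

### 5.1. Proof of Proposition 5.1

Cover $\overline\Omega$ by finitely many charts. In the boundary charts, flatten $\partial\Omega$ by a bi-Lipschitz map and extend functions by odd reflection. Eigenfunctions of $\mathcal L$ then solve equations of the same form in a whole disc, with a larger $K$. We use Theorem 4.1 with this $K$ and put $a=a_0$. A *chart ball* is a ball $B$ such that $NB$ lies in a chart.

Normalize $\|f\|=\Lambda^{-3}$ and set $v(t)=e^{it\mathcal L}f$. The next lemma uses Gaussian localization in the time frequency, as in [16, 25].

**Lemma 5.2.** *Let $B$ be a chart ball of radius $r\approx1/\log\Lambda$. Let $k=2^j$ satisfy $2\Lambda\le k^{1+\gamma_0}$ and $k\le\Lambda^{1-c}$. Put $\mathsf t=Cr^2(\log k)^{-a}$ if $k$ is admissible for the coefficient rescaled from $NB$ to $B_N$, and $\mathsf t=Cr^2$ otherwise. If $|v|\le e^{-3k}$ on $[t_0-\mathsf t,t_0+\mathsf t]\times B$, then $|v(t_0)|\le e^{-\vartheta k/2}$ on $3B$.*

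*Proof.* Take $s$ as in the corresponding case of Theorem 4.1, and put $\tilde s=s/(Kr^2)$. The constant in $\mathsf t$ is chosen so that $\mathsf t\ge3k/\tilde s$. For $|\lambda|\le2\Lambda$ set
$$U_n=f_n\Big(\frac{\mathcal L-\lambda}{\tilde s}\Big)v(t_0),\qquad f_n(x)=x^ne^{-kx^2},\qquad U=(U_0,\dots,U_{2k-1}).$$
We have $(\mathcal L-\lambda)U_n=\tilde sU_{n+1}$, while $|f_n|\le1$ for $n\le2k$ and $|f_{2k}|\le e^{-k}$. Thus, after rescaling, $|U|\le1$ and $|PU|\le s(|U|+e^{-k})$.

Shifting the contour by $\pm i$ gives $|\hat f_n(\sigma)|\le Ce^{k-|\sigma|}$. Writing $U_n$ as a Fourier integral of $v(t_0+\sigma/\tilde s)$, we get $|U_n|\le Ce^{-2k}$ on $B$. Theorem 4.1 now yields $|U_0|\le e^{-\vartheta k}$ on $3B$. Finally,
$$v(t_0)=\frac{\sqrt{k/\pi}}{\tilde s}\int_{\mathbb R}U_0\,d\lambda,$$
and the range $|\lambda|>2\Lambda$ contributes at most $Ce^{-k}$, because $\tilde s\le\Lambda$. ∎

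Put $J=\log_2\Lambda$ and $\gamma_1=\gamma_0/10$. Fix an integer $n_0$ with $3\cdot2^{-n_0}\le\vartheta/2$.

Given $x_*\in\Omega$, there is a chain of chart balls $B^0,\dots,B^n$, with radii comparable to $1/J$ and $n\le\gamma_1J/n_0$, such that $2B^0\subset\omega$, $B^{i+1}\subset3B^i$ and $x_*\in3B^n$. The inclusions refer to the corresponding subsets of $\overline\Omega$. Each of the boundedly many changes of chart requires a bounded number of additional balls.

To $B^i$ assign $k_i=2^{j_0-n_0i}$, where $j_0$ is an integer in $[(1-2\gamma_1)J,(1-\gamma_1)J]$. By (2.6) and averaging over $j_0$, we can arrange that at most $CJ^{3/4}$ of the $k_i$ are not admissible for their balls. The times in Lemma 5.2 then satisfy
$$\sum_i\mathsf t_i\le CJ^{-2}\big(J^{1-a}+J^{3/4}\big)\le T_\Lambda,$$
which fixes the constant in $T_\Lambda$.

Suppose that the asserted inequality fails with a large constant in the exponent. The entire function $z\mapsto e^{-z\mathcal L}f$ has norm at most $e^{\Lambda|z|}$. The two-constants theorem on $\{|z|<2T_\Lambda\}$, followed by interpolation with the Hölder bound, gives
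$$|v|\le e^{-c\Lambda T_\Lambda}\le\exp(-3\cdot2^{j_0})\quad\text{on }[-T_\Lambda,T_\Lambda]\times B^0.$$
Applying Lemma 5.2 along the chain, and shortening the time interval by $\mathsf t_i$ at each end at step $i$, we obtain $|f(x_*)|\le e^{-\sqrt\Lambda}$. Since $x_*$ is arbitrary, this contradicts $\|f\|=\Lambda^{-3}$. ∎

### 5.2. Proof of Theorem 1.1

We use the iteration of [18]. Put $T_j=T_{2^j}$ and $p_j=2^jT_j$, so that $p_{j+1}\le2p_j$.

By Proposition 5.1 and duality, for every state $y_j$ there is a control of norm at most $e^{Cp_j}\|y_j\|$ which makes the solution orthogonal to $E_{2^j}$ after time $T_j$. At that time the solution has norm at most $e^{2Cp_j}\|y_j\|$. After a free evolution of length $5CT_j$, it is a state $y_{j+1}$ with
$$\|y_{j+1}\|\le e^{-3Cp_j}\|y_j\|.$$
The next control therefore has norm at most $e^{-Cp_j}\|y_j\|$.

Start from $y_0$ at the index $j_0$. The controls are summable in $L^2$, the states tend to zero, and the total time is at most
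$$C\sum_{j\ge j_0}j^{-1-a}\le Cj_0^{-a}.$$
This is at most $T$ for a suitable $j_0\le C(1+T^{-1/a})$. Extend the control by zero up to time $T$. Its norm is at most $Ce^{Cp_{j_0}}\|y_0\|$, which is the stated bound. ∎

## 6. Final comments

**Comment 1.** By duality, Theorem 1.1 is equivalent to the observability inequality
$$\|e^{-T\mathcal L}f\|^2\le C_T\int_0^T\|e^{-t\mathcal L}f\|^2_{L^2(\omega)}dt,\qquad f\in L^2(\Omega).$$
The constant is the same for all coefficients with a given $K$. In particular it is uniform along any homogenizing sequence, periodic or not.

**Comment 2.** We do not claim that the doubly exponential cost is optimal. Our method does not give a spectral inequality with constant $e^{C\sqrt\Lambda}$.

**Comment 3.** The dimension is used in Section 2.2 and in Proposition 3.1, and by [10] the theorem is false in higher dimension. The independence of time is used in Section 5, and nothing is asserted here about time dependent coefficients.

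## Appendix. Proof of Lemma 2.2

Put $M=\varepsilon^{-c_0}$ and $L=|\log\varepsilon|$, with $c_0\le1/100$.

*Mollification.* Testing with a cut-off function shows that the measure $\Delta H-\operatorname{div}E$ has locally mass at most $CM$. Let $H_1$ be the mollification of $H$ at scale $\varepsilon^{1/4}$. By (2.3), translations of that size change $\nabla H$ by at most $C\varepsilon^{1/5}$ in $L^1$. Hence the mollification of $1_{\mathcal F}$, multiplied by $|\nabla H_1|$, has integral at most $C\varepsilon^{1/5}$. The mollification of $\operatorname{div}E$ is uniformly $O(\varepsilon^{1/3})$. Therefore, on $D_3$,
$$\Delta H_1\ge-\mu_1-M1_{\{|\nabla H_1|\le\varepsilon^{1/10}\}},\qquad\|\mu_1\|_1\le\|\mu\|_1+1/L.$$
Moreover $|\Delta H_1|\le C\varepsilon^{-1/2}$ and $\|\Delta H_1\|_1+\|\nabla H_1\|_2^2\le CM$.

*An obstacle problem.* Let $\delta_0=M^{-3}$. Let $\Phi=H_1+y$ minimize
$$\int_{D_3}\tfrac12|\nabla\Phi|^2+M^8(y-\delta_0)_+\qquad\text{over }0\le y\in H_0^1(D_3).$$
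By standard regularity for variational inequalities [15], $\Phi\in W^{2,p}$ for all finite $p$. The function $m=\Delta\Phi$ satisfies
$$m=\Delta H_1\le0\ \text{ on }\{y=0\},\qquad m=0\ \text{ on }\{0<y<\delta_0\},\qquad0\le m\le M^8\ \text{ on }\{y\ge\delta_0\}.$$
The maximum principle gives $|\Phi|\le1$.

Comparison with $y=0$ gives $\|\nabla y\|_2^2\le CM$ and $|\{y>2\delta_0\}|\le CM^{-4}$. Also,
$$\int|\nabla\min(y,2\delta_0)|^2\le2\delta_0\|\Delta H_1\|_1\le CM^{-2}.$$
Thus $\|\nabla y\|_1\le C/M$, which proves the approximation in (ii).

*The negative part.* Write $m_-=\nu+\mu_2$, where $0\le\mu_2\le\mu_1$, $0\le\nu\le M$, and $\nu$ vanishes outside $\{y=0,\ |\nabla\Phi|\le\varepsilon^{1/10}\}$.

Let $0\le\zeta\in C_c^2(D_3)$ with $\|\zeta\|_{C^2}\le1$, and put $I=\int\zeta|m|$. Since $|\nabla\zeta|^2\le C\zeta$ and $\int\zeta|\nabla\Phi|^2\le C+I$, the $L\log L$ estimate for singular integrals [24], applied to $\zeta\Phi$, gives
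$$\int\zeta|\nabla^2\Phi|\le C\int\zeta|m|\log(2+|m|)+C\le Cc_0LI+CL\|\mu_1\|_1+C.$$

Choose a smooth function $0\le\beta\le1$, equal to one on $[0,\varepsilon^{1/10}]$ and zero beyond $\varepsilon^{1/20}$, with $t|\beta'(t)|\le C/L$. Then
$$\operatorname{div}\big(\beta(|\nabla\Phi|)\nabla\Phi\big)=\beta(|\nabla\Phi|)\,m+O(|\nabla^2\Phi|/L).$$
Test this identity with $\zeta(1-y/\delta_0)_+$. Wherever this function is positive we have $m\le0$, and so
$$\int\zeta\nu\le\frac CL\int\zeta|\nabla^2\Phi|+CM^3\varepsilon^{1/20}.$$
For small $c_0$ it follows that $\int\zeta m_-\le I/4+C(\|\mu\|_1+1/L)$, that is,
$$\int\Phi\Delta\zeta=\int\zeta m\ge\frac I2-C\Big(\|\mu\|_1+\frac1L\Big).$$
The left side is bounded, which proves (ii). It differs from $\int H\Delta\zeta$ by at most $C/M\le1/L$, which proves (i). ∎
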